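\documentclass{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{prop}[Thm]{Proposition}
\newtheorem{lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[Thm]{Remark}
\newtheorem{ques}[Thm]{Question}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}
\title{On the rigidity of holomorphic vertex operator algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every unitary holomorphic vertex operator algebra is defined over a real number field. In particular, there are only countably many of them up to isomorphism, and they admit no nontrivial continuous families, at any central charge. The proof joins two layers of the theory by a lattice of necks. The resulting higher genus surface splits into genus-$0$ pieces of bounded size, and this writes the derivative of a family as a sum of local operators. As the lattice is refined, only a change of basis survives. As an application, we show that there are finitely many unitary holomorphic vertex operator algebras of given central charge and bounded complexity.
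\end{abstract}
\maketitle

\section{Introduction}
By Ocneanu rigidity, a modular category cannot be deformed and is defined over a number field \cite{ENO}. One may ask whether the same holds for the chiral conformal field theories that realize modular categories. The rigidity conjecture predicts that a strongly rational vertex operator algebra (VOA) has no nontrivial deformation, see \cite{LQ}. H\"ohn asked for more, namely that only finitely many VOAs share a given modular category and central charge \cite{Hohn}. The basic case is that of holomorphic VOAs. Their representation category is trivial, so Ocneanu rigidity says nothing about them.

The known results rest on classification or on explicit generators. Holomorphic VOAs are classified for $c=8,16$ \cite{DM}, and for $c=24$ when the weight one space is nonzero, see \cite{Sch,EMS,MS} and the references there. For $c=32$ the lattice examples alone number more than $10^9$ \cite{King}. Huang described first order deformations by a cohomology theory \cite{Hu14}, and Linshaw and Qi proved their triviality for simple affine VOAs at positive integral level \cite{LQ}. Rational VOAs with $c=1$ are classified in \cite{GR}. To our knowledge, it was not known for any $c\geq 24$ that the unitary holomorphic VOAs of central charge $c$ form a countable set.

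In this paper we settle the rigidity problem for families of unitary holomorphic VOAs.

\begin{Thm}\label{main1}
Every unitary holomorphic VOA is defined over a real number field. There are only countably many such VOAs up to isomorphism, and all members of a connected continuous family of them are isomorphic.
\end{Thm}

We show that any such VOA is joined to one with algebraic structure constants by a unitary algebraic arc (Definition \ref{def:arc}). Theorem \ref{main1} then follows from our second theorem.

\begin{Thm}\label{main2}
All members of a unitary algebraic arc of holomorphic VOAs are isomorphic.
\end{Thm}

The method comes from the work of Liu and Ruan on $\Z/2\Z$ permutation gauging \cite{LR}, which builds on \cite{LX}. They show that the genus-$0$ data of two layers, joined at several places, are the higher genus data of a single layer. A Fourier transform exchanges the two natural ways of cutting the joined surface, and a circle with the Kirby colour disconnects the layers again. We use an analytic version of this twisted/untwisted correspondence, summarized in Table \ref{tab}.

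\begin{table}[h]
\centering
\begin{tabular}{c|c}
Modular category $\mathcal C$ \cite{LR} & Holomorphic VOA $V$\\ \hline
Two layers $\mathcal C\boxtimes\mathcal C$ & A torus and its mirror image\\ \hline
The algebra $\bigoplus_X X\boxtimes\bar X$ & A neck joining the two tori\\ \hline
Fourier transform & Cutting across the necks instead of around them\\ \hline
Cutting property of the Kirby colour & Averaging over the twist of a neck\\ \hline
\end{tabular}
\caption{The correspondence used in this paper}\label{tab}
\end{table}

The reason for passing to higher genus is locality. A torus cannot be cut into small pieces by disjoint circles. Two tori joined by a fine lattice of necks can, and this surface gives a tensor network of bounded local pieces. The derivative of the network along a family is a sum over the pieces. After the necks are removed by averaging, each term becomes a local operator of $V$ (Theorem \ref{thm:local}). A chiral theory has no marginal operator, so the sum reduces to a change of basis when the lattice is refined.

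Several ingredients have precedents. Brehm and Runkel build lattice models from a full conformal field theory by cutting holes at the vertices of a lattice \cite{BR}. Henriques and Tener obtain point insertions from rotated extended ones \cite{HT}. The principle that deformations come from marginal operators is standard in physics. Invariants of structure constants are used to separate Hopf algebras in \cite{Meir}.

Our results require unitarity and holomorphicity. We do not prove that Huang's cohomology vanishes, and we obtain H\"ohn's finiteness only under a bound on the complexity (Corollary \ref{cor:finite}).

The paper is organized as follows. Section 2 recalls VOAs and sewing. In Section 3 we lift a VOA to a real family and bound the variation of its correlation functions. In Section 4 we construct the two-layer surface and prove the local formula for the derivative. In Section 5 we prove Theorem \ref{main2}. Section 6 contains Theorem \ref{main1} and other applications, and Section 7 some questions.

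\section{Some background}
\subsection{Preliminaries of vertex operator algebras}
We refer to \cite{CKLW,Zhu} for the basic notions. All complex VOAs are of CFT type: $V=\bigoplus_{n\geq0}V_n$ with $V_0=\C\one$.

\subsubsection{Notations}
\begin{itemize}
\item $Y(a,z)=\sum_m a_{(m)}z^{-m-1}$ is the field of $a$, and $|a|$ is the weight of $a$.
\item $\omega$ is the conformal vector, $c$ is the central charge, and $P_n$ is the projection onto $V_n$.
\item $C_2(V)$ is the span of the vectors $a_{(-2)}b$.
\item $\OO(V)$ is the span of the vectors $a\circ b=\operatorname{Res}_z z^{-2}(1+z)^{|a|}Y(a,z)b$, so $V/\OO(V)$ is the Zhu algebra.
\item $\Lambda=\Z+\ii\Z$ is the square lattice.
\end{itemize}

If $L_1V_1=0$, there is a unique invariant bilinear form with $(\one,\one)=1$ \cite{Li}. Different weight spaces are orthogonal, and for $|a|=|b|$ we have
\begin{equation}\label{eq:form}
(a,b)\one=\operatorname{Res}_z z^{-1}Y\big(e^{zL_1}(-z^{-2})^{L_0}a,z^{-1}\big)b .
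\end{equation}

We call $V$ \emph{holomorphic} if it is simple, $C_2$-cofinite and rational, $L_1V_1=0$, and $V$ is its only irreducible module. In this case $c\in8\Z$. Moreover $V$ is spanned by ordered monomials in the negative modes of finitely many vectors \cite{GN}, so
\begin{equation}\label{eq:dim}
\dim V_n\leq e^{C\sqrt n}.
\end{equation}
We call $V$ \emph{unitary} if it has a real form $V_\R$, containing $\one$ and $\omega$, on which \eqref{eq:form} is positive definite. This gives a Hilbert norm on $V$ and its tensor powers. We say that $V$ is \emph{defined over} $K$ if it is the complexification of a VOA over $K$.

\subsection{Preliminaries of sewing}
A \emph{bordered surface} is a compact Riemann surface from which the interiors of finitely many disjoint closed coordinate discs $\{|w|\leq1\}$ have been removed. It is \emph{planar} if it is connected of genus $0$. A \emph{parametrized curve} is a holomorphic embedding of a neighbourhood of the circle $|w|=1$. We cut along it and cap the two sides using the coordinates $w$ and $1/w$.

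For a planar surface $S$ with $k$ boundary circles, let $T(S):V^{\otimes k}\to\C$ be the genus-$0$ correlation function in the given coordinates, with $T(S)(\one,\dots,\one)=1$. Write $T^{(n)}(S)$ for its restriction to total weight $n$. Two legs of such tensors are \emph{contracted} by inserting $\sum e\otimes e'$, where $e$ and $e'$ run over dual bases for \eqref{eq:form}. For unitary $V$ this is $\sum e\otimes e$, over an orthonormal basis of $V_\R$. We denote contractions by a dot.

We will use the following results.

\begin{Thm}\label{thm:known}
Let $V$ be holomorphic.
\begin{enumerate}
\item \textup{(Huang \cite{Hu97})} If a parametrized curve cuts a planar surface $S$ into $S_1$ and $S_2$, then $T(S_1)\cdot T(S_2)=e^{c\Gamma}T(S)$, where $\Gamma$ depends only on the geometry.
\item \textup{(Zhu \cite{Zhu})} The torus one-point functions of $V$, normalized by $q^{L_0-c/24}$, are covariant under $\mathrm{SL}_2(\Z)$ with the character $S\mapsto1$, $T\mapsto e^{-2\pi\ii c/24}$.
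\item \textup{(Gui \cite{Gui})} Take a conformal block on a holomorphic family of compact Riemann surfaces, possibly disconnected. Choose finitely many pairs of marked points, with disjoint coordinate discs of radii $r_j,r_j'$ containing no other marked point. Assume that every component has a further marked point. Then the series obtained by contracting the $j$-th pair with $q_j^{L_0}$ converges absolutely and locally uniformly for $|q_j|<r_jr_j'$. On each sewn surface with all $q_j\neq0$ its sum is a conformal block, which is nonzero if the original block is nonzero.
\end{enumerate}
\end{Thm}

The further marked points in (3) can always be supplied by inserting $\one$.

\begin{lem}\label{lem:decay}
Let $V$ be unitary and holomorphic. Let $S$ be planar, and suppose that its coordinate discs stay embedded and disjoint when their radii are increased to $e^{2\varepsilon}$. Then
\[
\sum_n e^{2\varepsilon n}\|T^{(n)}(S)\|^2<\infty ,
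\]
with a uniform bound on compact subsets of a holomorphic family of such surfaces.
\end{lem}
\begin{proof}
On $V_\R$, the tensor of the mirror surface $\bar S$ is the complex conjugate of $T(S)$. So the sum is the series of Theorem \ref{thm:known}(3) for $S\sqcup\bar S$, with all $q_j=e^{2\varepsilon}$. For a family $S_b$, use the holomorphic family $(b,b')\mapsto S_b\sqcup\overline{S_{\bar b'}}$.
\end{proof}

A \emph{presentation} $\PP$ of a bordered surface $X$ is a finite set of disjoint parametrized curves that cut $X$ into planar pieces. Let $Z_V(\PP)$ be the contraction of the tensors of the pieces. By Lemma \ref{lem:decay} and \eqref{eq:dim}, it converges absolutely in orthonormal bases and has finite norm. By Theorem \ref{thm:known}(3), it is nonzero if $X$ is connected with nonempty boundary.

The next proposition is the familiar fact that the conformal anomaly depends only on $c$. We include the proof, since the independence of $V$ is essential for us.

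\begin{prop}\label{prop:anomaly}
Let $\PP,\PP'$ be presentations of a connected bordered surface $X$ with nonempty boundary, and fix $c$. There is $\kappa\in\C^\times$ such that $Z_V(\PP)=\kappa Z_V(\PP')$ for every unitary holomorphic $V$ of central charge $c$.
\end{prop}
\begin{proof}
By Theorem \ref{thm:known}(1), the claim holds when we add a curve inside a piece, or erase a curve between two different pieces. These moves settle the planar case. They allow us to replace a curve by a disjoint parallel one, and so to change it by any isotopy or reparametrization. They also turn any presentation into a pants decomposition, and they realize the elementary move inside a four-holed sphere. The pants complex is connected \cite{HLS}, so it remains to compare two nonseparating curves in a one-holed torus.

Shrinking the hole multiplies both tensors by the same operator $\epsilon^{L_0}$. So we may take the hole small, and isot{o}pe each curve to a closed geodesic of the flat metric. The two tensors are then Zhu's one-point functions for two homology bases, up to factors depending only on $c$ and the geometry. Now apply Theorem \ref{thm:known}(2).
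\end{proof}

Let $\langle v_1(x_1)\cdots v_n(x_n)\rangle_L$ denote the correlation function on $E_L=\C/L\Lambda$ in the flat coordinates $z-x_i$, normalized to be $1$ when all $v_i=\one$. The normalizing factor comes from the character of $V$ at $\tau=\ii$, which is positive. We omit the subscript when $L=1$. Then
\begin{equation}\label{eq:scale}
\begin{aligned}
\langle v_1(Lz_1)\cdots v_n(Lz_n)\rangle_L&=L^{-\sum|v_i|}\langle v_1(z_1)\cdots v_n(z_n)\rangle,\\
\langle v_1(\ii x_1)\cdots v_n(\ii x_n)\rangle_L&=\ii^{-\sum|v_i|}\langle v_1(x_1)\cdots v_n(x_n)\rangle_L .
\end{aligned}
\end{equation}
The second identity follows from Proposition \ref{prop:anomaly}, applied to a presentation and its rotation. In particular $\langle v\rangle=0$ unless $4$ divides $|v|$.

\section{Lifting a vertex operator algebra to a real family}
In this section we place a unitary holomorphic VOA in an algebraic family. We then show that its tensors vary along the family in a controlled way.

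\subsection{Families}
Fix homogeneous vectors $u^1=\omega,u^2,\dots,u^r$ of positive weight. A \emph{word} is a vector
\[
u^{i_1}_{(m_1)}\cdots u^{i_k}_{(m_k)}\one ,
\]
and its \emph{length} is $\sum_j|u^{i_j}|$. A \emph{monomial} is a word with all $m_j<0$. Its length is at most its weight. Suppose that each $u^i_{(m)}u^j$ with $m\geq0$ has been written as a linear combination of monomials. We call the finitely many coefficients the \emph{basic constants}.

\begin{lem}\label{lem:straight}
A word of length $\ell$ is a linear combination of monomials, whose coefficients are universal rational polynomials of degree at most $\ell$ in the basic constants.
\end{lem}
\begin{proof}
Move the nonnegative modes to the right, where they kill $\one$. Each commutator replaces modes of $u^i$ and $u^j$ by modes of monomials of weight less than $|u^i|+|u^j|$, multiplied by one basic constant. By the iterate formula, a mode of a monomial acts on a given word as a finite rational combination of products of modes of its generators. So each commutator lowers the length and raises the degree by one. Induct on $\ell$.
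\end{proof}

\begin{defn}
Let $A$ be an integral domain, finitely generated over $\Q$ or $\R$. A \emph{family} over $A$ is a graded VOA $\VV$ over $A$ with $c\in\Q$, $\VV_0=A\one\cong A$ and $L_1\VV_1=0$, together with vectors $u^i$ as above, such that
\begin{itemize}
\item[(F1)] the monomials span $\VV$ over $A$;
\item[(F2)] $(u^i_{(-1)})^N\one\in C_2(\VV)$ for some $N$ and all $i$;
\item[(F3)] $u^i\in\OO(\VV)$ for all $i$.
\end{itemize}
For a real point $s:A\to\R$, the \emph{fibre} is $V^s=\VV\otimes_s\C$, with real form $\VV\otimes_s\R$.
\end{defn}

\begin{prop}\label{prop:fibres}
Every fibre is holomorphic, and $\dim V^s_n$ does not depend on $s$. If one fibre is unitary, then so are all fibres over the same connected component of the set of real points.
\end{prop}
\begin{proof}
By (F1) and (F2), $V^s$ is $C_2$-cofinite. Its Zhu algebra is generated by the classes of the $u^i$. By (F3) it is $\C$, and the class of $\omega$ is zero. So the lowest weight of any nonzero ideal is $0$, and $V^s$ is simple. A simple self-dual $C_2$-cofinite VOA of CFT type with semisimple Zhu algebra is rational \cite{McR}. Hence $V^s$ is holomorphic.

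Let $G_n$ be the matrix of \eqref{eq:form} on the monomials of weight $n$. Its entries lie in $A$. Since the form on $V^s$ is nondegenerate, and by Nakayama's lemma,
\[
\dim V^s_n=\operatorname{rank}s(G_n)\leq\operatorname{rank}G_n\leq\operatorname{rank}_A\VV_n\leq\dim V^s_n .
\]
Thus $s(G_n)$ has constant rank, and so its signature is constant on connected components.
\end{proof}

\begin{defn}\label{def:arc}
An \emph{algebraic arc} is a family together with real points $s_t$, $t\in[0,1]$, such that each function $t\mapsto s_t(a)$ is real analytic and algebraic over $\R(t)$. We write $V^t=V^{s_t}$. The arc is \emph{unitary} if all $V^t$ are unitary for their given real forms.
\end{defn}

\begin{prop}\label{prop:lift}
For every unitary holomorphic $V$ there is a unitary algebraic arc with $V^0=V$ and with $V^1$ defined over a real number field.
\end{prop}
\begin{proof}
Choose $u^i\in V_\R$ whose monomials span $V_\R$ \cite{GN}. Condition (F2) holds in $V_\R$ by $C_2$-cofiniteness. Condition (F3) holds because the Zhu algebra is $\C$ and the zero mode of $u^i$ kills $\one$. Write these finitely many relations in terms of monomials. Let $A\subset\R$ be the $\Q$-algebra generated by their coefficients and the basic constants. By Lemma \ref{lem:straight}, the $A$-span $\VV$ of the monomials is a family. Its fibre at the inclusion $s_0:A\to\R$ is simple and surjects onto $V$, so it equals $V$.

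Choose a transcendence basis $x=(x_1,\dots,x_d)$ in $A$. The generators of $A$ are rational functions of $x$ and of one primitive element, which is a simple root of its minimal polynomial over $\Q(x)$. By the implicit function theorem, $s_0$ extends to real points depending analytically and algebraically on the values of the $x_j$ near $x\in\R^d$. Move these values along a segment to a nearby rational point. At the endpoint, $A$ is mapped into a real number field. The arc is unitary by Proposition \ref{prop:fibres}.
\end{proof}

\subsection{Variation along an arc}
Fix a unitary algebraic arc. The real weight $n$ spaces form an analytic Euclidean vector bundle over $[0,1]$. Choose monomials which form a basis at $t=0$. Apply the Gram--Schmidt process without division, using the determinant formula. This gives orthogonal analytic sections $v_j(t)$, each with finitely many zeros. Dividing out these zeros and normalizing, we obtain an analytic orthonormal frame
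\[
e_j(t)=\pm v_j(t)/\|v_j(t)\| .
\]

From now on we identify all $V^t$ as graded Hilbert spaces by these frames. The contraction $\sum e_j\otimes e_j$ is then independent of $t$. We write $T_t(S)$ for the tensor of $V^t$.

\begin{lem}\label{lem:variation}
For each $k$ there is $C$ with the following property. For every planar $S$ with $k$ boundary circles, every interval $I\subset[0,1]$ and every $n$,
\[
\int_I\|\partial_tT_t^{(n)}(S)\|\,dt\leq Ce^{C\sqrt n}\,\sup_{t\in I}\|T^{(n)}_t(S)\| .
\]
\end{lem}
\begin{proof}
Evaluate $T_t(S)$ on monomials of total weight $n$. The changes of coordinates apply at most $n$ operators $L_m$ with $m>0$, and each adds $2$ to the length. So the value is a linear combination of vacuum coefficients of words of length at most $3n$, with coefficients independent of $t$. By Lemma \ref{lem:straight}, it is a polynomial of degree at most $3n$ in the basic constants. In the same way, the entries of $G_m$ have degree at most $4m$. By \eqref{eq:dim}, the coefficients of the $v_j$ of weight at most $n$ have degree $e^{O(\sqrt n)}$.

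Let $\varphi(t)$ be the real or imaginary part of an entry of $T_t^{(n)}(S)$ in the frame. Then $\varphi$ is analytic, and $\varphi^2$ is a quotient of two polynomials of degree $e^{O(\sqrt n)}$ in the basic constants. The basic constants and $t$ are meromorphic functions on one fixed compact Riemann surface. Hence $(\varphi^2)'$ either vanishes identically or has at most $e^{O(\sqrt n)}$ zeros. So $\varphi$ is monotone on each of at most $e^{O(\sqrt n)}$ intervals, and $\int_I|\varphi'|\leq e^{O(\sqrt n)}\sup_I|\varphi|$. The constants do not depend on $S$. Finally sum over the entries, whose number is $e^{O(\sqrt n)}$.
\end{proof}

\begin{defn}
An \emph{amplitude} of a bordered surface $X$ is a function $t\mapsto\kappa Z_{V^t}(\PP)$, where $\PP$ is a presentation of $X$ and $\kappa\neq0$ is independent of $t$.
\end{defn}

Contractions of amplitudes are amplitudes. For connected $X$ with nonempty boundary, any two amplitudes differ by a factor independent of $t$, by Proposition \ref{prop:anomaly}. The normalized torus correlation functions are amplitudes, because all $V^t$ have the same character.

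\section{Calculus on the two-layer surface}
We keep the unitary algebraic arc fixed, and put
\[
r=\tfrac1{20},\qquad\rho=\tfrac9{10}.
\]

\subsection{Necks and tiles}
Let $L\geq6$ be an integer. Divide $E_L$ into unit squares with centres in $\Lambda/L\Lambda$. Let $\bar E_L$ be the mirror image of $E_L$, with holomorphic coordinate $\bar z$. At a corner $p$ of the squares, use the coordinates $u=z-p$ on $E_L$ and $u'=\overline{z-p}$ on $\bar E_L$.

For each corner choose an angle $\theta_p\in[0,2\pi]$. Remove the discs $|u|\leq r/2$ and $|u'|\leq r/2$, and identify the annuli $r/2<|u|,|u'|<2r$ by
\[
uu'=q_p,\qquad q_p=r^2e^{\ii\theta_p}.
\]
This is the \emph{neck} at $p$. Choose distinct centres $x_1,\dots,x_n$ with $n\geq1$, and remove the discs $|z-x_i|<r$ from the first layer. We obtain a connected bordered surface $X(\theta)$. On the $i$-th boundary circle we insert $r^{-L_0}a_i$, which is the insertion of $a_i$ in the flat coordinate.

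Let $e$ be an edge with endpoints $p,p'$. Consider the rhombus of points which, seen from both $p$ and $p'$, make an angle less than $\pi/8$ with $e$. Take its part outside the necks, in both layers. Suppose that $e$ leaves $p$ in the direction $\alpha$. Join the two copies through the neck at $p$ by the spiral sector
\[
\Big|\arg u-\alpha-\theta_p\,\frac{\log(2r/|u|)}{\log4}\Big|<\frac\pi8,\qquad \frac r2\leq|u|\leq2r,
\]
and do the same at $p'$. At $|u|=r/2$ the middle of this sector has $\arg u'=-\alpha$, so it meets the rhombus of the second layer. The result is an annulus $A_e\subset X(\theta)$, which depends only on $(\theta_p,\theta_{p'})$. Annuli of different edges are disjoint.

Choose a parametrized core curve $\gamma_e$ in $A_e$. A holomorphic family of Riemann surfaces is trivial near a compact annulus in a fibre. So a choice made at one value of $(\theta_p,\theta_{p'})$ extends holomorphically to nearby $(q_p,q_{p'})$, and stays inside $A_e$. By compactness, we can divide $[0,2\pi]^2$ into finitely many Borel cells, and choose $\gamma_e$ so that it extends holomorphically to a neighbourhood of the closure of each cell. We make one such choice for horizontal edges and one for vertical edges, and use them for all $L$.

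The curves $\gamma_e$ cut $X(\theta)$ into \emph{tiles} $S_x$, one for each centre $x$. A tile consists of two discs joined along four arcs. So it is planar with four boundary circles, and it has a fifth if $x$ is one of the $x_i$. Apart from this distinction, its shape depends only on the four angles at the corners of its square. All tiles, for all $L$, lie in finitely many compact subsets of holomorphic families.

\begin{lem}\label{lem:ac}
There is an interval $I\subset[0,1]$ such that, with suprema taken over all tiles $S$,
\[
\sup_S\sup_{t\in I}\|T_t(S)\|<\infty,\qquad \sup_S\int_I\|\partial_tT_t(S)\|\,dt<\infty .
\]
Each map $t\mapsto T_t(S)$ is absolutely continuous on $I$ in the Hilbert norm.
\end{lem}
\begin{proof}
By Lemma \ref{lem:decay}, there is $\varepsilon>0$, depending only on the geometry, such that
\[
M(t)=\sup_S\sum_ne^{2\varepsilon n}\|T^{(n)}_t(S)\|^2
\]
is finite for every $t$. The function $M$ is lower semicontinuous. By Baire's theorem it is bounded on some interval $I$. Lemma \ref{lem:variation} now bounds $\int_I\|\partial_tT^{(n)}_t(S)\|\,dt$ by a constant times $e^{C\sqrt n-\varepsilon n}$, which is summable.
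\end{proof}

\subsection{The derivative as a local operator}
The vectors $a_i$ below have constant coordinates in the frame.

\begin{Thm}\label{thm:local}
For almost every $t\in I$ there are vectors $B_{k,l}\in V^t_k$ and linear maps $F_{k,l}:V^t\to V^t_k$, for $k,l\geq0$, with the following properties. They vanish unless $4$ divides $l$, and
\begin{equation}\label{eq:bounds}
\|B_{k,l}\|\leq C\rho^k3^l,\qquad\|F_{k,l}(a)\|\leq C_a\,\rho^k3^l .
\end{equation}
For all $L\geq6$, $n\geq 1$, distinct $x_1,\dots,x_n\in\Lambda/L\Lambda$ and all $a_1,\dots,a_n$,
\begin{equation}\label{eq:local}
\begin{aligned}
\partial_t\langle a_1(x_1)\cdots a_n(x_n)\rangle_L=\sum_{k,l}L^{-l}\Big(&\sum_{i=1}^n\langle a_1(x_1)\cdots F_{k,l}(a_i)(x_i)\cdots a_n(x_n)\rangle_L\\
&+\sum_{x\neq x_1,\dots,x_n}\langle B_{k,l}(x)\,a_1(x_1)\cdots a_n(x_n)\rangle_L\Big),
\end{aligned}
\end{equation}
where $x$ runs over $\Lambda/L\Lambda$.
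\end{Thm}

\begin{proof}
We compare two amplitudes of $X(\theta)$.

For the first, cut around the necks. Take the normalized correlation functions on $E_L$ and $\bar E_L$, and contract them with $q_p^{L_0}$ at every corner $p$. Call the result $Z_t(\theta)$. Averaging over $\theta_p$ replaces $q_p^{L_0}$ by the projection onto $\C\one$. So, with $d\theta$ the uniform probability measure,
\begin{equation}\label{eq:average}
\int Z_t(\theta)\,d\theta=\langle a_1(x_1)\cdots a_n(x_n)\rangle_L .
\end{equation}

For the second, cut along the curves $\gamma_e$. Let $N_t(\theta)$ be the contraction of the tensors of all tiles. Then
\[
N_t(\theta)=\kappa(\theta)Z_t(\theta),
\]
where $\kappa(\theta)\neq0$ is independent of $t$. On the closure of each cell, $N_t$ and $Z_t$ are continuous and nowhere zero as tensors. So $\kappa^{-1}$ is bounded, for each fixed $L$ and choice of the $x_i$.

No tile is glued to itself. By the Cauchy--Schwarz inequality, the contraction is bounded by the product of the norms of the tensors. Let $N_{t,x}$ be the contraction of all tiles other than $S_x$. By Lemma \ref{lem:ac}, the product rule and Fubini's theorem, for almost every $t\in I$,
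\begin{equation}\label{eq:product}
\partial_t\langle a_1(x_1)\cdots a_n(x_n)\rangle_L=\sum_x\int\kappa(\theta)^{-1}N_{t,x}(\theta)\cdot\partial_tT_t(S_x)\,d\theta .
\end{equation}
There are countably many choices of $L$, of the $x_i$ and of frame vectors $a_i$. So one null set serves for all of them.

Next we localize the term of $x$. Let $D_x\subset X(\theta)$ be the part lying over the disc $|z-x|\leq\rho$. It consists of two discs joined by the four necks at the corners of the square. It contains $S_x$, and it meets no other neck and no other marked disc. The complement $R_x$ of $S_x$ in $D_x$ is connected, with Euler characteristic $-4$ and six boundary circles. Hence it is planar. We use two more amplitudes.
\begin{itemize}
\item $U_t$ is the amplitude of $D_x$ obtained by contracting the tensors of the two discs with $q_p^{L_0}$ at the four corners.
\item $W_t$ is the amplitude of the complement of $D_x$ obtained by contracting the two torus correlation functions with $q_p^{L_0}$ at all other corners. It has one leg at $x$ in each layer.
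\end{itemize}
The operator product expansion gives $W_t\cdot U_t=Z_t$. By Proposition \ref{prop:anomaly},
\[
T_t(R_x)\cdot T_t(S_x)=\kappa_0\,U_t,\qquad N_{t,x}=\kappa_x\,W_t\cdot T_t(R_x),
\]
with nonzero factors independent of $t$. The factor $\kappa_0$ depends only on the four angles of the square and on whether the square is marked. Its inverse is bounded, as before. Since $Z_t\neq0$, we get $\kappa=\kappa_0\kappa_x$. Therefore the integrand in \eqref{eq:product} equals
\[
W_t\cdot\big(\kappa_0^{-1}\,T_t(R_x)\cdot\partial_tT_t(S_x)\big).
\]

The bracket depends only on the four angles of the square, and $W_t$ depends only on the other angles. So the two can be averaged separately. The average of $W_t$ is the product of the two torus correlation functions, with no necks. For almost every $t$, the average of the bracket is a vector in the Hilbert completion of $V^t\otimes V^t$. If $x$ is unmarked, it is a vector $B$. If $x=x_i$, it is a vector $F(a_i)$, linear in $a_i$. Neither $B$ nor $F$ depends on $L$, on $x$ or on the other insertions.

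These vectors are inserted in discs of radius $\rho$. In the flat coordinates, their components of weight $(k,l)$ therefore have norm $O(\rho^{k+l})$. The second layer carries no other insertion, so it contributes the one-point function $v\mapsto L^{-l}\langle v\rangle$ on $V^t_l$. Let $B_{k,l}$ and $F_{k,l}$ be the results of applying $\langle\,\cdot\,\rangle$ to the second factor. This functional vanishes unless $4$ divides $l$. Its norm on $V^t_l$ is $O(3^l)$, since a disc of radius $1/3$ embeds in $E_1$. This proves \eqref{eq:bounds} and \eqref{eq:local}.
\end{proof}

\section{Rigidity}
We now let $L$ tend to infinity. Fix a value of $t$ for which Theorem \ref{thm:local} holds, and write $V=V^t$.

\begin{prop}\label{prop:limit}
There is a linear map $f:V\to V$, which does not raise weights, such that
\begin{equation}\label{eq:torus}
\partial_t\langle a_1(z_1)\cdots a_n(z_n)\rangle=\sum_{i=1}^n\langle a_1(z_1)\cdots f(a_i)(z_i)\cdots a_n(z_n)\rangle
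\end{equation}
for all $n\geq1$, all $a_i$ and all distinct torsion points $z_i\in E_1$.
\end{prop}

\begin{proof}
Apply \eqref{eq:local} to the configuration rotated by $\ii$, and rotate back using \eqref{eq:scale}. We get the same identity with $B_{k,l}$ replaced by $\ii^{-k}B_{k,l}$, and with a new $F$ satisfying the same bounds. Averaging over the four rotations, we may assume that
\[
B_{k,l}=0\quad\text{unless $4$ divides both $k$ and $l$.}
\]

Take the $a_i$ homogeneous. Let $L$ run over large multiples of the orders of the $z_i$, and put $x_i=Lz_i$. By \eqref{eq:scale} and \eqref{eq:local}, the left side of \eqref{eq:torus} equals
\begin{equation}\label{eq:sum}
\sum_{i,k,l}L^{|a_i|-k-l}\langle\cdots F_{k,l}(a_i)(z_i)\cdots\rangle+\sum_{k,l}L^{-k-l}\sum_y\langle B_{k,l}(y)\,a_1(z_1)\cdots a_n(z_n)\rangle ,
\end{equation}
where $y$ runs over the $L$-torsion points other than the $z_i$. We show that \eqref{eq:sum} is a polynomial in $L$ up to an error $O(1/L)$, and we compute its constant term.

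Choose $\delta>0$ such that the closed discs of radius $2\delta$ around the $z_i$ are embedded and disjoint. Put $\sigma=47/50$, so that $\rho<\sigma<1-r$. Amplitudes have finite norm, uniformly in compact families. This gives three estimates for $u\in V_k$ and $v\in V_m$, with constants depending on the $a_i$ and $z_i$:
\begin{align}
|\langle\cdots v(z_i)\cdots\rangle|&\leq C\delta^{-m}\|v\|,\label{e1}\\
|\langle u(y)\,a_1(z_1)\cdots a_n(z_n)\rangle|&\leq C(\delta/8)^{-k}\|u\|&&\text{if all }|y-z_i|\geq\delta/4,\label{e2}\\
\|P_mY(u,j)a_i\|&\leq C\sigma^{-k}2^m|j|^{m-k-|a_i|}\|u\|&&\text{for }j\in\C^\times.\label{e3}
\end{align}
For \eqref{e3} with $j=1$, use the disc of radius $2$ with holes of radius $r$ at $0$ and radius $\sigma$ at $1$. The general case follows by homogeneity.

\emph{The terms with $F$.} By \eqref{eq:bounds} and \eqref{e1}, the terms with $k+l>|a_i|$ sum to $O(1/L)$. The others form a polynomial in $L$.

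\emph{The terms with $B_{0,l}$.} Write $B_{0,0}=b\one$. Since $l=0$ or $l\geq4$, these terms sum to
\[
b\,(L^2-n)\langle a_1(z_1)\cdots a_n(z_n)\rangle+O(L^{-2}).
\]

\emph{The terms with $k\geq4$, away from the insertions.} There are at most $L^2$ points $y$ at distance at least $\delta/4$ from all $z_i$. By \eqref{e2}, they contribute $O(L^{-2})$.

\emph{The terms with $k\geq4$, near $z_i$.} Write $y=z_i+j/L$ with $j\in\Lambda$ and $0<|j|<\delta L/4$. The operator product expansion turns the term of $(k,l,y)$ into
\[
\sum_mL^{|a_i|-m-l}\big\langle\cdots\big(P_mY(B_{k,l},j)a_i\big)(z_i)\cdots\big\rangle .
\]
By \eqref{eq:bounds}, \eqref{e1} and \eqref{e3}, the part with $m>|a_i|$ is at most
\[
C(\rho/\sigma)^k(3/L)^l\,|j|^{1-k}L^{-1}.
\]
Since $k\geq4$ and $\sum_j|j|^{-3}<\infty$, these parts sum to $O(1/L)$. For $m\leq|a|$ define
\[
G_{m,l}(a)=\sum_{k\geq4}\ \sum_{j\in\Lambda\setminus\{0\}}P_mY(B_{k,l},j)a .
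\]
By \eqref{e3}, this sum converges absolutely and has norm $O(3^l)$. Extending the range of $j$ from $|j|<\delta L/4$ to all of $\Lambda\setminus\{0\}$ changes \eqref{eq:sum} by $O(L^{-2})$. So the remaining contribution is
\[
\sum_{m+l\leq|a_i|}L^{|a_i|-m-l}\langle\cdots G_{m,l}(a_i)(z_i)\cdots\rangle+O(1/L).
\]

Thus \eqref{eq:sum} is a polynomial in $L$ plus $O(1/L)$. It is also independent of $L$, so it equals the constant term of this polynomial. This gives \eqref{eq:torus} with
\[
f(a)=-b\,a+\sum_{m+l=|a|}\big(F_{m,l}(a)+G_{m,l}(a)\big).\qedhere
\]
\end{proof}

Let $f_0$ be the weight preserving part of $f$. For an analytic section $a$ of a weight space, define $\nabla a=\partial_ta+f_0(a)$ at our fixed value of $t$, where $\partial_t$ differentiates the coordinates in the frame.

\begin{lem}\label{lem:gauge}
We have $\nabla(a_{(m)}b)=(\nabla a)_{(m)}b+a_{(m)}\nabla b$ for all $m$. Moreover $\nabla\one=\nabla\omega=0$, and $f_0$ is antisymmetric.
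\end{lem}
\begin{proof}
For fixed weights, the torus correlation functions of all members of the arc lie in one finite dimensional space: the meromorphic functions on $E_1^n$ with poles of bounded order along the diagonals. Evaluation at finitely many torsion configurations is injective on this space. So \eqref{eq:torus} holds for all distinct $z_i$, with the derivative taken in this space.

Put $z_i=\epsilon y_i$, multiply by $\epsilon^{\sum|a_i|}$ and let $\epsilon\to0$. The limit of a torus correlation function is the correlation function $\langle\,\cdot\,\rangle_\C$ on the plane. Terms of lower weight disappear. The limit is linear on a finite dimensional space, so it commutes with $\partial_t$. Hence, for all sections $a_i$,
\[
\partial_t\langle a_1(y_1)\cdots a_n(y_n)\rangle_\C=\sum_i\langle a_1(y_1)\cdots(\nabla a_i)(y_i)\cdots a_n(y_n)\rangle_\C .
\]
Expand the case $n=3$ in $y_1-y_2$, and compare it with the case $n=2$. We find that
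\[
w=\nabla(a_{(m)}b)-(\nabla a)_{(m)}b-a_{(m)}\nabla b
\]
has vanishing two-point function with every vector. Since \eqref{eq:form} is nondegenerate, $w=0$. The relation $\one_{(-1)}\one=\one$ then gives $\nabla\one=0$.

Let $\nu=\nabla\omega$. Differentiating $\omega_{(1)}b=|b|\,b$ gives $\nu_{(1)}=0$. By skew-symmetry,
\[
0=\nu_{(1)}\omega=2\nu-L_{-1}L_1\nu ,
\]
so $\nu=L_{-1}J$ for some $J\in V_1$. Differentiating $\omega_{(2)}J'=0$ for $J'$ of weight one gives $0=\nu_{(2)}J'=-2J_{(1)}J'$. So $J=0$, by nondegeneracy, and $\nu=0$.

Formula \eqref{eq:form} involves only the products, the grading, $\one$ and $\omega$. Hence $\partial_t(a,b)=(\nabla a,b)+(a,\nabla b)$. Applied to the orthonormal frame, this says that $f_0$ is antisymmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $\mathbf c_N(t)$ be the list of coordinates, in the frame, of $\one$, $\omega$ and all products $a_{(m)}b$ in which $a$, $b$ and $a_{(m)}b$ have weight at most $N$. It is an analytic curve in a finite dimensional real representation of the compact group
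\[
G=\prod_n\mathrm O(\dim V_n,\R).
\]
By Lemma \ref{lem:gauge}, for almost every $t\in I$ its velocity lies in the complexified tangent space of its orbit. So every $G$-invariant polynomial has zero derivative along $\mathbf c_N$ almost everywhere on $I$. By analyticity, it is constant on $[0,1]$.

Invariant polynomials separate the orbits of a compact group. Hence for any $t,t'$ the set
\[
\{g\in G:\ g\,\mathbf c_N(t)=\mathbf c_N(t')\}
\]
is nonempty. These sets are compact and decrease with $N$. An element of their intersection is an isomorphism $V^t\to V^{t'}$, which preserves the real forms.
\end{proof}

\section{Some applications}
A \emph{continuous family} of unitary holomorphic VOAs consists of products, vacuum vectors and conformal vectors on a fixed graded Euclidean space, depending continuously on a parameter. Each member is required to be the real form of a unitary holomorphic VOA, with the given inner product as its invariant form.

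\begin{proof}[Proof of Theorem \ref{main1}]
The first statement follows from Proposition \ref{prop:lift} and Theorem \ref{main2}.

A holomorphic VOA is the span of its monomials modulo the radical of \eqref{eq:form}. By Lemma \ref{lem:straight}, it is therefore determined, with its real form, by the weights of its generators and by the basic constants. These can be taken algebraic, so there are only countably many possibilities.

In a connected continuous family, each invariant polynomial in $\mathbf c_N$ is continuous and takes countably many values. So it is constant. The last paragraph of the proof of Theorem \ref{main2} now applies.
\end{proof}

This applies in particular to $c=24$ and $V_1=0$, where no classification is used.

\begin{Cor}
Every unitary holomorphic VOA with $c=24$ and $V_1=0$ is defined over a real number field. A connected continuous family of unitary holomorphic VOAs which contains the moonshine module contains no other isomorphism class.
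\end{Cor}

We also obtain a finiteness statement. Say that a unitary holomorphic $V$ has \emph{complexity at most $N$} if $V_\R$ has generators $u^1=\omega,\dots,u^r$ as in (F1) such that
\begin{itemize}
\item $r\leq N$ and $|u^i|\leq N$;
\item (F2) holds with exponent $N$;
\item each $u^i$ is a linear combination of vectors $a\circ b$ with $|a|+|b|\leq N$.
\end{itemize}
Every unitary holomorphic VOA has finite complexity.

\begin{Cor}\label{cor:finite}
For given $c$ and $N$, there are only finitely many unitary holomorphic VOAs of central charge $c$ and complexity at most $N$, up to isomorphism.
\end{Cor}
\begin{proof}
We may fix $r$ and the weights $|u^i|$. For each such VOA, record the basic constants and the coefficients of the relations (F2) and (F3), written in terms of monomials. This gives a subset $\mathcal S$ of a finite dimensional real vector space. It suffices to treat one irreducible component $Y$ of its Zariski closure.

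Let $A=\R[Y]$. The points of $\mathcal S\cap Y$ are Zariski dense in $Y$, so $A$ embeds in the ring of functions on them. Let $\VV$ be the $A$-span of the monomials in the product of the corresponding real forms. By Lemma \ref{lem:straight}, it is a family. Its fibres are simple, so over $\mathcal S\cap Y$ they are the given VOAs.

The set $Y(\R)$ has finitely many connected components. Two points of one component are joined by a semialgebraic path. After subdivision and reparametrization, this path is a finite chain of algebraic arcs. If the component meets $\mathcal S$, these arcs are unitary by Proposition \ref{prop:fibres}. By Theorem \ref{main2}, each component contributes at most one isomorphism class.
\end{proof}

\section{Some observations and questions}

\subsection{On chirality}
In Proposition \ref{prop:limit}, the only bulk operators that could survive the limit have weight $1$ or $2$. In a chiral theory these have nonzero spin, and the rotation of the square lattice removes them. In a full conformal field theory, an operator of weight $(1,1)$ has spin zero and is not removed. This agrees with the existence of moduli for such theories.

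\subsection{On the rigidity conjecture}
Unitarity provides the norms in Lemmas \ref{lem:decay} and \ref{lem:variation}. We need them because a single term of \eqref{eq:product} is not a conformal block, so its convergence does not follow from the sewing theorem. Holomorphicity makes the amplitude of a surface unique up to a scalar.

\begin{ques}
Does Theorem \ref{thm:local} extend to strongly rational VOAs, with the modular category governing the contraction of the tiles? Does it extend to first order deformations that are not tangent to a unitary arc?
\end{ques}

\subsection{On H\"ohn's finiteness problem}
By Corollary \ref{cor:finite}, the unitary holomorphic case of H\"ohn's problem is equivalent to the following question.

\begin{ques}
Is the complexity of a unitary holomorphic VOA bounded in terms of its central charge?
\end{ques}

\end{document}
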